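\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\par}
\newcommand{\neu}{\refstepcounter{subsection}\vspace{1ex}{\bf(\thesubsection)}\quad}

\begin{document}
\title{\bf Fundamental groups of Milnor fibres\\ of rational surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every finitely presented group generated by elements of finite order has a
central extension which is the fundamental group of a Milnor fibre of a
rational surface singularity. All Coxeter groups and Thompson's simple group
$V$ occur without extension, and every finitely presented group occurs as a
subgroup. The same groups are realised by links of isolated rational threefold
singularities. For hyperbolic groups, generation by torsion is also necessary.
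\end{abstract}

\section{Introduction}

The infinitesimal deformation theory of rational surface singularities is
remarkably uniform. Altmann and Stevens \cite{AS} showed that the multiplicity
alone fixes the number of generators of the obstruction space $T^2$ and of all
higher $T^n$. Much less is known about the smoothings which this theory
governs. The Milnor fibre $F$ over the Artin component is simply connected, and
$b_1(F)=0$ on every component \cite{GS}. Finite non-abelian fundamental groups
were found in \cite{SSW} and \cite{AW}; examples built from line arrangements
are studied in \cite{PS} and \cite{Mo}.

We show that $\pi_1(F)$ can be arbitrarily complicated, even if the fundamental
cycle is reduced. Call $G$ a {\em torsion Wirtinger group} if it has a finite
presentation
\[
G=\big\langle\, g_1,\dots,g_n \;\big|\; g_j^{m_j}=1\ \ (1\le j\le n),\quad
w_\nu\, g_{i_\nu}w_\nu^{-1}=g_{k_\nu}^{\pm1}\ \ (1\le\nu\le N)\,\big\rangle
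\]
with $m_j\geq2$ and arbitrary words $w_\nu$. Our main result, Theorem
(\ref{main}), says that {\em every torsion Wirtinger group is the fundamental
group of a Milnor fibre of a rational surface singularity}. The examples named
in the abstract are derived in (\ref{groups}). Some condition on torsion is
needed: by (\ref{hyp}), a hyperbolic group is a quotient of such a $\pi_1(F)$
if and only if it is generated by elements of finite order. We do not obtain a
complete list of the groups themselves. In particular, we do not know whether
every finite group occurs without a central extension.

The closest earlier results concern links. Building on \cite{KK}, Koll\'ar
\cite{K1} realised every finitely presented group with finite abelianisation by
the link of an isolated Cohen--Macaulay threefold singularity. This gives
Milnor fibres of normal surface singularities, which by (\ref{hyp}) cannot in
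general be rational. Groups with $H_1(G,\Q)=H_2(G,\Q)=0$ were realised by
rational singularities of dimension six in \cite{KK}, and of dimensions four and
five in \cite{K2}, where the question of which groups occur in dimension three
is recorded as open. Corollary (\ref{three}) supplies all torsion Wirtinger
groups in dimension three. On the topological side, every finitely presented
group is the fundamental group of a planar Lefschetz fibration \cite{GGP}, and
Wirtinger presentations are realised by knotted surfaces \cite{Ku}. These
constructions do not yield smoothings.

The proof has three ingredients:
\begin{itemize}
\item[(1)] The picture deformations of de Jong and van Straten \cite{JS} turn
smoothings into arrangements of discs. Each intersection point gives a
relation. Intersection numbers are constant under deformation, so unwanted
intersections cannot be removed; they have to be made harmless.
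\item[(2)] We arrange the discs in bundles, so that the group is a free
product. Through the arrangement we thread auxiliary discs, called guides,
which wind around a generator in a prescribed way.
\item[(3)] Each guide is replaced by a cable of nearby discs. The cable is
pinched at all but two of the marked points on the guide, and this imposes one
Wirtinger relation.
\end{itemize}

Section 2 recalls picture deformations and treats two local models. The
arrangement of bundles and guides is written down in Section 3, and its group
is computed in Section 4. The last section adds the cables and draws the
consequences.

{\bf Notation:} The deformation parameter is $\tau$, and $\m$ is the maximal
ideal of $\C\{x,\tau\}$. We work over a small disc $D$ around $x=0$ and take
$\tau\neq0$ small compared with $D$. The rescaled coordinate is $\xi=x/\tau$.
Meridians are positively oriented.

\section{Pictures and their groups}

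\neu\label{pic}
A {\em picture} consists of finitely many {\em branches} $y=f_i(x,\tau)$ with
$f_i\in\m$, pairwise distinct for $\tau=0$, and finitely many {\em marked
points} $P=(x_P,y_P)$ with $x_P,y_P\in\tau\C\{\tau\}$, each lying on some
branch. We require that, for $\tau\ne0$, the branches meet over $D$ only in
marked points, and transversally. The picture is {\em standard} if, for all
$i\neq j$, some marked point lies on the $i$-th branch but not on the $j$-th.

For fixed $\tau\ne0$, let $W$ be the blow-up of $D\times\C$ in the marked
points, minus the strict transforms of the branches.

{\bf Theorem:} (\cite{JS}, 4.4, 4.7 and 5.1; see also \cite{NP}, \cite{PS})
{\em A standard picture determines a smoothing of a rational surface
singularity with reduced fundamental cycle. Its Milnor fibre is homotopy
equivalent to $W$.}

The singularity is $X(C,l)$ in the notation of \cite{JS}. Here $C=\bigcup C_i$
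is the curve at $\tau=0$, and $l_i$ is the number of marked points on the
$i$-th branch. Our condition of being standard says $l_i>C_i\cdot C_j$ for all
$j\neq i$; for smooth branches it is that of \cite{NP}.

{\bf Remark:} For $\tau\ne0$ the function $f_i-f_j$ has $C_i\cdot C_j$ zeros in
$D$, counted with multiplicity. Hence, once we exhibit $C_i\cdot C_j$ distinct
common points of two branches, they meet nowhere else and are transversal.

\neu\label{gen}
The fundamental group of the complement of the branches in $D\times\C$ is
generated by the meridians in a general fibre $x={\rm const}$. Indeed, away from
finitely many fibres the complement is a fibre bundle, and it has a section
$y\gg0$ over all of $D$. Passing to $W$ kills, for each marked point $P$, the
meridian $\rho_P$ of the exceptional curve. This $\rho_P$ is homotopic to the
loop in a nearby fibre which encircles the branches through $P$.

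We denote by $E_P\subset W$ the punctured exceptional curve and put
$L_P:=\pi_1(E_P)$. This is also the group of the part of $W$ over a small ball
around $P$. It is generated by meridians of the branches through $P$ whose
product is $1$.

\neu\label{cross}
The first local model identifies meridians.

{\bf Lemma:}
{\em In a bidisc with coordinates $(\eta,x)$, consider $m\ge2$ graphs over the
$\eta$-disc which meet only at the origin, and transversally there. Add the
lines $\eta=s,2s,\dots,Ms$. Blow up the origin and the $mM$ double points, and
remove the strict transforms. The resulting group is generated by one element
$\gamma$ with $\gamma^m=1$. The meridians of the graphs equal $\gamma$, and
those of the lines equal $\gamma^{-1}$.}

{\bf Proof:}
Take a smaller $\eta$-disc containing $s,\dots,Ms$ but not $0$. Over it, the
complement of the curves is a product. Its group is the product of two free
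groups, on meridians $\mu_1,\dots,\mu_m$ of the graphs and
$\nu_1,\dots,\nu_M$ of the lines. As in (\ref{gen}), these generate the group of
the whole complement. The double points give $\mu_i\nu_\ell=1$ for all $i,\ell$,
and the origin gives $\mu_1\cdots\mu_m=1$.
\qed

\neu\label{cluster}
The second model is a cluster of $m+1$ branches which behaves like one branch
with a meridian of order $m$. Let $m\geq2$, $\theta\neq0$, and put
\[
\theta_\ell:=e^{2\pi i\ell/(m+1)}\,\theta\quad(\ell\in\Z/(m+1)),\qquad
\Theta(t):=t^{m+1}-\theta^{m+1}.
\]
The curves $y=\Theta(t)/(t-\theta_\ell)$ meet only in the points
$(\theta_k,0)$. Through this point pass the $m$ curves with $\ell\neq k$.

{\bf Lemma:}
{\em Blow up these points in $\{|t|\le2|\theta|\}\times\C$ and remove the strict
transforms. The resulting group is generated by one element $a$ with $a^m=1$.
Each meridian equals $a$, and so does the loop around all $m+1$ curves.}

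{\bf Proof:}
For $|t|<|\theta|$, the M\"obius map $u\mapsto\Theta(t)/(t-u)$ sends the ray
$[1,\infty]\cdot\theta_\ell$ to a path in the fibre from $y=0$ to the $\ell$-th
curve. These paths are disjoint except at $y=0$ and depend continuously on $t$.
They define generating meridians $\mu_\ell$, which we renumber in
counterclockwise order. As $t$ tends radially to $\theta_k$, all paths but the
$k$-th shrink to $y=0$, whereas the $k$-th curve stays away from it. So
$\mu_{k+1}\cdots\mu_{k+m}=1$ for all $k$. Two consecutive relations give
$\mu_{k+1}=\mu_{k+m+1}=\mu_k$. Hence all $\mu_\ell$ equal one element $a$ with
$a^m=1$, and their product is $a^{m+1}=a$.
\qed

\section{The frame of a presentation}

\neu\label{normal}
Let $G$ be a torsion Wirtinger group. Since the generators have finite order,
the words $w_\nu$ may be taken positive. We introduce a new generator for each
intermediate conjugate of $g_{i_\nu}$, and then write every generator twice.
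This gives
\[
G=\big\langle\, a_1,b_1,\dots,a_n,b_n\;\big|\; a_j^{m_j}=b_j^{m_j}=1,\ \ R\,\big\rangle,
\]
where each relation $r\in R$ has one of the forms
\[
(+)\ \ a_j=b_k\,,\qquad (-)\ \ a_j^{-1}=b_k\,,\qquad
({\rm c})\ \ a_jb_ia_j^{-1}=b_k\,.
\]
We call $j$ the {\em owner} of $r$. The set $R$ contains $a_j=b_j$ for every $j$,
and we may assume $n\geq2$. When $j$ is understood we write $m$ for $m_j$.

\neu\label{data}
To a relation $r$ with owner $j$ we attach the rational functions
\[
v_r(\xi):=\lambda_r\,\frac{\xi-\alpha_r}{\xi-\beta_r}\,,\qquad
\varphi_r:=\frac{v_r^m}{v_r^m-1}\,,\qquad\mbox{so that}\quad
\frac{\varphi_r}{\varphi_r-1}=v_r^m\,.
\]
The function $\varphi_r$ takes the value $0$ only at $\alpha_r$ and the value $1$
only at $\beta_r$. It has $m$ simple poles $o_{r,e}$, $e\in\Z/m$, given by
$v_r(o_{r,e})=\exp(2\pi ie/m)$.

We choose all $\alpha_r,\beta_r$ distinct, and then general $\lambda_r\ne0$ with
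$|\lambda_r|\neq1$. If $r\neq r'$ have the same owner, then
$\varphi_r(\infty)\ne\varphi_{r'}(\infty)$, and $\varphi_r-\varphi_{r'}$ has $2m$
distinct zeros. These are the points where the degree two function
$v_r/v_{r'}$ is an $m$-th root of unity. They move with
$\lambda_r/\lambda_{r'}$, while $o_{r,e}$ moves with $\lambda_r$. So all these
zeros and all $\alpha_r$, $\beta_r$, $o_{r,e}$ are pairwise distinct.

Next we choose polynomials $t_j(\xi)$ and $u_j(\xi)$ with
\[
t_j=v_r+O\big((\xi-\alpha_r)^2\big),\qquad u_j=v_r^{-1}+O\big((\xi-\beta_r)^2\big)
\qquad\mbox{for all $r$ with owner $j$.}
\]
We may add general multiples of $\prod(\xi-\alpha_r)^2$ and
$\prod(\xi-\beta_r)^2$, respectively. Thus all roots can be assumed simple, with
the additional roots distinct from each other and from the points above. Note
that
\[
\varphi_r=-t_j^m+O(t_j^{m+1})\ \mbox{ near }\alpha_r\,,\qquad
\varphi_r-1=u_j^m+O(u_j^{m+1})\ \mbox{ near }\beta_r\,.
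\]

\neu\label{split}
The graph of $\varphi_r$ has contact of order $m$ with the constants $0$ and $1$.
Tangencies are not allowed in a picture, so we replace each of the two constants
by a cluster. Fix $j$, let $t=t_j$ have degree $d$, and use the notation of
(\ref{cluster}) with $\theta:=\tau^{(m-1)d}$.

{\bf Lemma:}
{\em There is $T\in\C\{\tau\}[\xi]$ such that the functions
$p_\ell:=T-t^m+\Theta(t)/(t-\theta_\ell)$ have the following properties.
\begin{itemize}
\item[\rm(1)] They lie in $\m$, and $p_\ell|_{\tau=0}=\kappa_\ell\,x^{(m-1)d}$
with distinct constants $\kappa_\ell$.
\item[\rm(2)] At each of the $d$ solutions of $t(\xi)=\theta_k$, the $m$
functions $p_\ell$ with $\ell\ne k$ have the same value.
\item[\rm(3)] If $r$ has owner $j$, then at the solution near $\alpha_r$ this
is also the value of $\varphi_r$.
\end{itemize}}

{\bf Proof:}
The common value in (2) is $T-t^m$. Near $\alpha_r$ write
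$\varphi_r+t^m=t^{m+1}G_r$ with $G_r$ holomorphic. The ring
$\C\{\tau\}[\xi]/(\Theta(t))$ is a product of local rings, one for each root of
$t$. Hence there is $T_1\in\C\{\tau\}[\xi]$ of degree $<(m+1)d$ with
$T_1\equiv G_r$ modulo $\Theta(t)$ near each $\alpha_r$. Then
$T:=\theta^{m+1}T_1$ satisfies (3). Finally,
\[
p_\ell=\theta_\ell\, t^{m-1}+\theta_\ell^2\,t^{m-2}+\dots+\theta_\ell^m+\theta^{m+1}T_1\,.
\]
In the first summand, the order in $\tau$ and the degree in $\xi$ both equal
$(m-1)d$. In the others, the order exceeds the degree. Substituting
$\xi=x/\tau$ gives (1).
\qed

In the same way, starting from $u_j$ and $1-\varphi_r$, we obtain functions
$q_\ell$. The cluster replacing the constant $1$ consists of the $1-q_\ell$.

\neu\label{frame}
There will be $2n$ {\em bundles} $A_1,B_1,\dots,A_n,B_n$. We give each bundle $X$
its own centre $c_X\in\C$. If $r$ has owner $j$, if $e\in\Z/m_j$ and
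$X\neq A_j$, we are going to define $\xi_{r,e,X}\in\C\{\tau\}$ with constant term
$o_{r,e}$. Put
\[
\eps_X:=\prod_{r,e}\big(x-\tau\,\xi_{r,e,X}\big)\,,\qquad
z_r:=c_{A_j}+\eps_{A_j}\,\varphi_r(\xi)\,.
\]
The product runs over the pairs for which $\xi_{r,e,X}$ is defined. Their number
$N_X$ is positive, as $n\geq2$. We require $z_r=c_X$ at $\xi=\xi_{r,e,X}$, that
is,
\[
\frac{c_X-c_{A_j}}{\varphi_r(\xi_{r,e,X})}=
\tau^{N_{A_j}}\prod_{r',e'}\big(\xi_{r,e,X}-\xi_{r',e',A_j}\big)\,.
\]
At $\tau=0$ this system is solved by the $o_{r,e}$. Its Jacobian there is
diagonal and invertible, because the poles are simple. So the implicit function
theorem determines the $\xi_{r,e,X}$. For $\tau\neq0$ the right hand side is not
zero. Hence the $\xi_{r,e,X}$ differ from $o_{r,e}$, and they differ from each
other since the $c_X$ do.

The {\em members} of the bundles are the following graphs in the
$(x,w)$-plane:
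\[
\begin{array}{lll}
B_j: & w=c_{B_j}+\ell\,\eps_{B_j} & (\ell=1,\dots,m_j),\\[0.5ex]
A_j: & w=c_{A_j}+\eps_{A_j}\,p_\ell\ \mbox{ and }\ w=c_{A_j}+\eps_{A_j}(1-q_\ell)
 & (\ell\in\Z/(m_j+1)),\\[0.5ex]
 & w=z_r & (r\mbox{ with owner }j).
\end{array}
\]
The $z_r$ are the {\em guides}, and the other members are the {\em branches}. We
pass to the $(x,y)$-plane by
\[
y=H\cdot w\,,\qquad H:=\prod_{r,e}(x-\tau\,o_{r,e})\,,\qquad h:=\deg H\,.
\]
Since $H\varphi_r$ is a homogeneous polynomial of degree $h$ in $x$ and $\tau$,
each member becomes the graph of an element of $\m$. We mark four kinds of
points.
\begin{itemize}
\item The {\em poles} $\xi=o_{r,e}$, $y=0$. They lie on all members except $z_r$.
\item The {\em gates} $P_{r,e,X}$, given by $\xi=\xi_{r,e,X}$, $w=c_X$. They lie
on all members of $X$ and on $z_r$. We call them gates of $X$.
\item The {\em nodes}, where $m$ branches of a cluster meet as in Lemma
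(\ref{split})(2). The $p$-nodes near $\alpha_r$ and the $q$-nodes near $\beta_r$
lie on $z_r$.
\item The {\em crossings} of two guides with the same owner, over the zeros of
$\varphi_r-\varphi_{r'}$.
\end{itemize}
For $\tau\neq0$ these points have distinct $x$-coordinates. The whole
configuration is called the {\em frame}.

{\bf Proposition:}
{\em The members of the frame, with these marked points, form a picture.}

{\bf Proof:}
At $\tau=0$ a member of $X$ is $y=x^h(c_X+x^{N_X}\omega)$. Here $\omega$ is $\ell$,
$p_\ell|_{\tau=0}$, $1-q_\ell|_{\tau=0}$ or $\varphi_r(\infty)\neq0,1$. So the
members are distinct, and their intersection numbers can be read off. We apply
Remark (\ref{pic}). For a pair of members, let $\mu$ be the total number of
poles of their $w$-coordinates; a branch contributes $0$ and a guide $m_j$. The
pair shares $h-\mu$ of the marked poles.

If the bundles are different, the intersection number is $h$. The missing $\mu$
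points are gates, since $z_r$ meets each member of $X\ne A_j$ in the $m_j$ points
$P_{r,e,X}$.

Two members of the same bundle $X$ share the $N_X$ gates of $X$. If they belong
to the same cluster, with polynomial of degree $d$, the intersection number is
$h+N_X+(m-1)d$, and they share $(m-1)d$ nodes. Otherwise the intersection number
is $h+N_X$, and $\mu$ points are missing. For a guide and a branch these are $m$
nodes, and for two guides they are $2m$ crossings.
\qed

\section{The group of the frame}

\neu\label{free}
Let $W_0$ be the blow-up of $D\times\C$ in all marked points of the frame, minus
the strict transforms of the branches. The guides are {\em not} removed.

Fix disjoint closed discs $\Delta_X$ around the $c_X$. As $D$ and $\tau$ are
small, the branches of $X$ stay very close to $w=c_X$. The substitution $y=Hw$ is
a chart of the blow-up of the poles. It misses only the strict transforms of the
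vertical lines through them, where $w=\infty$. Let $V_X\subset W_0$ be the part
where $w\in\Delta_X$. Let $\Omega$ be the closure of the rest; it contains the
vertical lines.

We define characters $\chi_X\colon\pi_1(V_X)\to\Z/m_j$ for $X=A_j,B_j$ as the
winding numbers of
\[
\psi_{A_j}:=\prod_\ell\frac{w-c_{A_j}-\eps_{A_j}\,p_\ell}{w-c_{A_j}-\eps_{A_j}(1-q_\ell)}\,,
\qquad
\psi_{B_j}:=\prod_\ell\big(w-c_{B_j}-\ell\,\eps_{B_j}\big)\,.
\]
They are well defined modulo $m_j$, because $\psi_X$ has order $0$ or $\pm m_j$
along each exceptional curve in $V_X$.

{\bf Proposition:}
{\em
\begin{itemize}
\item[\rm(1)] The group $\pi_1(W_0)$ is the free product of the $\pi_1(V_X)$, and
$\pi_1(\Omega)$ maps trivially to it.
\item[\rm(2)] For each gate $P$ of $X$, the map $L_P\to\pi_1(V_X)$ is onto.
\item[\rm(3)] The character $\chi_{A_j}$ is an isomorphism.
\end{itemize}}

{\bf Proof:}
By (\ref{gen}), $\pi_1(V_X)$ is generated by any general fibre. In a fibre close
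to a gate $P$, all branches of $X$ are close to $P$. This proves (2). It also
shows that $\partial\Delta_X$ represents $\rho_P$, so it is trivial in $V_X$.

Without the vertical lines, $\Omega$ is the product of $D$ and the complement of
the open discs. Its group is freely generated by the loops $\partial\Delta_X$.
The meridians of the vertical lines lie in this part as well. So (1) follows
from van Kampen's theorem.

For (3), use the fibre coordinate $(w-c_{A_j})/\eps_{A_j}$. In every general fibre
the two clusters lie in the discs of radius $1/3$ around $0$ and $1$. The groups
of these two punctured discs therefore generate $\pi_1(V_{A_j})$, and each is
preserved by transport from fibre to fibre. Near a root of $t_j$, the first
cluster is the model (\ref{cluster}), up to an affine change of the fibre
coordinate. So the first disc contributes a cyclic group of order dividing $m$,
generated by its boundary loop. The same holds for the second disc. The product
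of the two boundary loops is $\partial\Delta_{A_j}=1$. Hence $\pi_1(V_{A_j})$ is
cyclic of order dividing $m$, and $\chi_{A_j}$ is onto.
\qed

By (1), all points of $\Omega$ may serve as one base point. The characters give a
surjection
\[
\pi_1(W_0)\longrightarrow G_0:=\big\langle\, a_1,b_1,\dots,a_n,b_n\;\big|\;
a_j^{m_j}=b_j^{m_j}=1\,\big\rangle\,.
\]
It sends the meridians in $V_{B_j}$ to $b_j$, and those of the two clusters in
$V_{A_j}$ to $a_j$ and $a_j^{-1}$.

\neu\label{transport}
By transversality, the strict transform $\tilde z_r$ of a guide is a disc
contained in $W_0$. We take its point over $\xi=o_{r,0}$, which lies in $\Omega$,
as base point. For each marked point $P$ on $z_r$, a path inside $\tilde z_r$
defines a homomorphism $\iota_P\colon L_P\to\pi_1(W_0)\to G_0$. It does not depend
on the path.

{\bf Lemma:}
{\em Let $r$ have owner $j$. Then $\iota_P$ sends every meridian to
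\begin{itemize}
\item[\rm(1)] $a_j$, if $P$ is a node near $\alpha_r$, and $a_j^{-1}$, if $P$ is a
node near $\beta_r$;
\item[\rm(2)] $b_k$, if $P=P_{r,0,B_k}$, and $a_jb_ka_j^{-1}$, if $P=P_{r,1,B_k}$.
\end{itemize}}

{\bf Proof:}
On a fixed small $\xi$-disc around $o_{r,e}$, the function
$\tau^{N_{A_j}}/(z_r-c_{A_j})$ converges for $\tau\to0$ to a univalent function
vanishing at $o_{r,e}$. Outside these discs $\varphi_r$ is bounded. So the locus
where $z_r$ is not in the interior of $\Delta_{A_j}$ consists of $m$ discs
$D_e\ni o_{r,e}$. Each of them is mapped by $z_r$ bijectively onto the complement
of that interior in $\mathbb P^1$.

Over the complement of the $D_e$, which is connected, $\tilde z_r$ lies in
$V_{A_j}$. Over $D_e$ it lies in $\Omega$, apart from one smaller disc in each
$V_X$, $X\neq A_j$, which contains the gate. This proves (1) and the first half
of (2).

For the second half we join $o_{r,0}$ to $o_{r,1}$ by the arc on which
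$v_r=e^{i\phi}$, $0\le\phi\le2\pi/m$. The arc avoids $\alpha_r$ and $\beta_r$, and
also $\infty$ since $|\lambda_r|\neq1$. We lift it to $\tilde z_r$, push it off
the smaller discs inside $D_0$ and $D_1$, and close it up in $\Omega$. This gives
a loop in $\Omega\cup V_{A_j}$. As $|\psi_{A_j}-1|<1$ on $\Omega$, its class is
$a_j^N$, where $N$ is the winding number along the arc of
\[
\psi_{A_j}\big|_{\tilde z_r}=\prod_\ell\frac{\varphi_r-p_\ell}{\varphi_r-1+q_\ell}\,.
\]
This function equals $1$ at both ends. For $\tau\to0$ it tends uniformly to
$v_r^{m(m+1)}$. Hence $N=m+1$, and the class is $a_j$.
\qed

\section{Cables}

\neu\label{cable}
For each relation $r$ we select a set $S_r$ of two marked points on $z_r$. In the
notation of (\ref{normal}), one of them is the gate $P_{r,0,B_k}$. The other is
\[
(+)\ \mbox{ a node near }\alpha_r\,,\qquad(-)\ \mbox{ a node near }\beta_r\,,\qquad
({\rm c})\ \mbox{ the gate }P_{r,1,B_i}\,.
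\]
By Lemma (\ref{transport}), the meridians at these two points represent the two
sides of $r$. No other guide passes through a point of $S_r$.

Let $M$ be a common multiple of the $m_j$ and let $K$ be large. Choose distinct
general constants $\sigma_{r,1},\dots,\sigma_{r,K}$ and put
\[
h_r:=\prod_{k=1}^K(x-\tau\sigma_{r,k})\cdot\prod_{P\in z_r,\ P\notin S_r}(x-x_P)\,.
\]
Here $P$ runs through the marked points of the frame. For $0<s\le1$, the
{\em cable} along $z_r$ consists of the $M$ branches
\[
y=Hz_r+\ell\, s\, h_r\qquad(\ell=1,\dots,M)\,.
\]
The $K$ points of $z_r$ over $x=\tau\sigma_{r,k}$ are called {\em ties}. We now
discard the guides, and keep the branches of the frame and all cables. Besides
the old marked points, we mark the ties and all further intersection points.

{\bf Proposition:}
{\em For $K\gg0$ this is a standard picture. The further intersection points are
double points. There is one near each $P\in S_r$ for every pair consisting of a
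frame branch through $P$ and a branch of the cable along $z_r$. The
diffeomorphism type of $W$ is independent of $s$, and for fixed small $\tau$ we
may take $s$ arbitrarily small.}

{\bf Proof:}
Two branches of one cable meet exactly over the simple zeros of $h_r$. Let $K$
exceed all intersection numbers of the frame. Then a cable branch has the same
intersection number as its guide with any branch outside its cable. Branches of
two different cables pass through all common points of their guides, so Remark
(\ref{pic}) settles this case.

Let $y=f$ be a branch of the frame. A branch of the cable along $z_r$ meets it in
the common points of $f$ and $z_r$ outside $S_r$. We need one more point for each
$P\in S_r$ on $f$. Substitute $x=x_P+\tau^Cx'$, where $C\geq2$ exceeds the orders
of all differences $x_P-x_Q$ in the frame. By Weierstra\ss\ preparation,
$Hz_r-f$ is a unit times the product of the $x-x_Q$ over the common points $Q$.
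Therefore
\[
Hz_r-f=\tau^{C'}x'\cdot{\rm unit}\,,\qquad h_r=\tau^{C''}\cdot{\rm unit}\,,
\]
with $C'$ independent of $K$ and $C''\geq K$. For $K>C'$ we find the holomorphic
solution $x'=\ell s\,\tau^{C''-C'}\cdot{\rm unit}$, which is not an old marked
point. By Remark (\ref{pic}) we have now found all intersections, and they are
transversal. The list shows that no third branch passes through a new point. All
of this holds uniformly for $0<s\leq1$, so the spaces $W$ form a locally trivial
family in $(\tau,s)$.

It remains to see that the picture is standard. A cable branch has double points
with at least two different branches. So has a branch of $B_k$, because $R$
contains $a_k=b_k$. A branch of $A_j$ contains a node missed by any other given
branch of the frame. It also contains the pole over $o_{r,0}$, which the cable
along $z_r$ misses.
\qed

\neu\label{main}
{\bf Theorem:}
{\em For every torsion Wirtinger group $G$ there is a rational surface
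singularity with reduced fundamental cycle and a smoothing of it whose Milnor
fibre has fundamental group $G$.}

{\bf Proof:}
By Theorem (\ref{pic}) it suffices to show $\pi_1(W)\cong G$ for the picture of
(\ref{cable}). For $S_r=\{P,Q\}$ consider the connected curve
$Z_r:=E_P\cup\tilde z_r\cup E_Q$ in $W_0$. These curves are pairwise disjoint. We
choose disjoint regular neighbourhoods $N_r$. Each consists of a thin tube around
$\tilde z_r$ and the preimages of small bidiscs around $P$ and $Q$, taken in the
coordinates
\[
\eta:=(y-Hz_r)/h_r\quad\mbox{and}\quad x\,.
\]
Thus $\pi_1(N_r)=L_P*L_Q$. Let $O\subset W_0$ be the complement of smaller closed
neighbourhoods of the same kind. It is homotopy equivalent to
$W_0\setminus\bigcup Z_r$. Hence $\pi_1(O)\to\pi_1(W_0)$ is onto, and its kernel is
normally generated by the meridians of the components of the $Z_r$.

For small $s$, the cables lie in the smaller neighbourhoods. Then
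$W=O\cup\bigcup N_r'$, where $N'_r$ arises from $N_r$ by removing the cable and
adding the punctured exceptional curves over the ties and the double points. The
sets $N_r'\cap O=N_r\cap O$ are connected.

{\em Step 1: a surjection $G\to\pi_1(W)$.}
The cable is given by $\eta=s,\dots,Ms$. So the part of $W$ over the bidisc at
$P\in S_r$ is the model (\ref{cross}). Let $\gamma_P$ be its generator; it
satisfies $\gamma_P^m=1$, where $m$ is the number of frame branches through $P$.
A meridian of $E_P$ lying in $O$ links each of these branches and each cable
branch once. Its class in $W$ is therefore $\gamma_P^{m-M}=1$. A meridian of
$\tilde z_r$ lying in $O$ encircles the cable. It is the loop $\rho$ of a tie,
hence trivial in $W$ too. So $\pi_1(O)\to\pi_1(W)$ factors through a map
\[
\Phi\colon\pi_1(W_0)\longrightarrow\pi_1(W)\,.
\]

The group of a general fibre of $W$ is generated by loops in $O$ and by the
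groups of the small discs containing the cables. Such a disc can be moved along
the tube into the bidisc at $P$, over an arc avoiding the other marked points,
with its boundary staying in $O$. There its group maps onto
$\langle\gamma_P\rangle$. Now $\gamma_P$ is a meridian of a frame branch and can be
represented in $O$. Hence $\Phi$ is onto.

Moving the disc from $P$ to $Q$ shows $\gamma_P^{-1}=\gamma_Q^{-1}$, the base
points being joined by a path in the tube. So $\Phi$ identifies all meridians in
$L_P$ and $L_Q$, transported along $\tilde z_r$. Apply this first to the relation
$a_k=b_k$. By Proposition (\ref{free})(2), the restriction of $\Phi$ to
$\pi_1(V_{B_k})$ factors through $\chi_{B_k}$. Thus $\Phi$ factors through $G_0$.
By Lemma (\ref{transport}) every $r\in R$ holds in $\pi_1(W)$, and we obtain a
surjection $G\to\pi_1(W)$.

{\em Step 2: an inverse.}
It suffices to extend the map $\pi_1(O)\to\pi_1(W_0)\to G$ to $\pi_1(W)$. Since $r$
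holds in $G$, all meridians in $\pi_1(N_r)=L_P*L_Q$ have the same image $g\in G$,
and $g^M=1$. So on $\pi_1(N_r)$ our map is a character $\chi$ with values in
$\langle g\rangle$. The function
\[
\Psi:=\prod_{\ell=1}^M\big(y-Hz_r-\ell s\,h_r\big)
\]
vanishes on $N_r$ along the cable, and to order $M$ along the exceptional curves
over the marked points of $z_r$ outside $S_r$. It has no other zeros there. Its
winding number $\nu$ is thus defined modulo $M$ on the complement of the cable in
$N_r$. On this complement we put
\[
\chi':=\chi\cdot g^{-\nu}\,.
\]
On the loop $\rho$ of a tie we have $\chi=1$ and $\nu=M$. On the loop $\rho$ of a
double point we have $\chi=g$ and $\nu=1$. Hence $\chi'$ descends to
$\pi_1(N_r')$. On $N_r\cap O$ the function $1/\eta$ is bounded, so
$\Psi/(y-Hz_r)^M=\prod_\ell(1-\ell s/\eta)$ is close to $1$ for small $s$. There we
get $\nu\equiv0$ modulo $M$, that is, $\chi'=\chi$. Van Kampen's theorem provides
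the extension.
\qed

\neu\label{groups}
Let us say that a group {\em occurs} if it is the fundamental group of a Milnor
fibre of a rational surface singularity with reduced fundamental cycle.

{\bf Corollary:}
{\em
\begin{itemize}
\item[\rm(1)] Every finitely generated Coxeter group occurs.
\item[\rm(2)] Let $G$ be finitely presented and generated by elements of finite
order. Then a central extension $1\to Z\to\widetilde G\to G\to1$ occurs, with $Z$
finitely generated. If $H_2(G,\Q)=0$, then $Z$ is finite.
\item[\rm(3)] If moreover $H_2(G,\Z)=0$, and $G$ is generated by elements of odd
order which are conjugate to their inverses, then $G$ itself occurs. This applies
to Thompson's infinite simple group $V$.
\item[\rm(4)] Every finitely presented group is a subgroup of a group which
occurs. In particular, groups with unsolvable word problem occur.
\end{itemize}}

{\bf Proof:}
(1) For involutions, $(gg')^k=1$ means $gg'g\cdots=g'gg'\cdots$ with $k$ letters
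on each side. This says that the first $k-1$ letters on the left conjugate the
last one into $g'$.

(2) Present $G$ on generators $g_j$ of orders $m_j$ with finitely many relators
$w_\nu$, and put
\[
\widetilde G:=\big\langle\, g_1,\dots,g_n\;\big|\;g_j^{m_j}=1,\ \
w_\nu g_jw_\nu^{-1}=g_j\ \mbox{ for all }j,\nu\,\big\rangle\,.
\]
The kernel $Z$ is generated by the central elements $w_\nu$. There is an exact
sequence $H_2(G,\Z)\to Z\to H_1(\widetilde G,\Z)$, whose last term is finite.

(3) Use such generators in (2), and add to $\widetilde G$ relations
$wg_jw^{-1}=g_j^{-1}$ which hold in $G$. Then $H_1(\widetilde G,\Z)=0$, so $Z=0$.
The group $V$ is finitely presented and simple and contains $S_3$ \cite{CFP}. It
is therefore generated by conjugates of a $3$-cycle. It is acyclic by \cite{SW}.

(4) Every finitely presented group embeds into a finitely presented acyclic group
$\Gamma$ \cite{BDM}. Let $G:=(\Gamma\times\Gamma)\rtimes\Z/2$, with $\Z/2$
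exchanging the factors. Killing this involution leaves the abelianisation of
$\Gamma$, which is trivial. So $G$ is generated by involutions, and (2) applies.
Since $H^2(\Gamma,Z)=0$, the extension splits over the first factor $\Gamma$.
\qed

\neu\label{three}
The total spaces of our smoothings give a statement in dimension three.

{\bf Corollary:}
{\em Every torsion Wirtinger group is the fundamental group of the link of an
isolated rational threefold singularity.}

{\bf Proof:}
The total space of a smoothing of a rational surface singularity has an isolated
singularity, which is rational by \cite{El}. Its link is an open book whose page
is the Milnor fibre $F$. The group of the link is thus the quotient of $\pi_1(F)$
on which the monodromy acts trivially. Since $F$ is a Stein surface,
$\pi_1(\partial F)\to\pi_1(F)$ is onto. The monodromy is the identity on
$\partial F$, so it already acts trivially on $\pi_1(F)$.
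\qed

\neu\label{hyp}
Finally we show that the hypothesis on torsion cannot be dropped.

{\bf Theorem:}
{\em For a word hyperbolic group $G$ the following are equivalent.
\begin{itemize}
\item[\rm(1)] $G$ is generated by elements of finite order.
\item[\rm(2)] $G$ is the quotient of $\pi_1(F)$ by a central subgroup, for some
Milnor fibre $F$ of a rational surface singularity.
\item[\rm(3)] $G$ is a quotient of $\pi_1(F)$ for some such $F$.
\end{itemize}}

{\bf Proof:}
Hyperbolic groups are finitely presented, so (1) implies (2) by Corollary
(\ref{groups}). Clearly (2) implies (3). Assume (3); then $G$ is a quotient of
$\pi_1(\partial F)$. The exceptional divisor of a good resolution is a tree of
rational curves $E_v$. By \cite{Mu}, $G$ is generated by elements $g_v$ such that
neighbours commute and $g_v^{-E_v^2}$ is the product of the neighbouring $g_w$ in
some order.

Suppose some $g_v$ has infinite order. Let $\Lambda$ be a connected component of
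the subgraph spanned by such vertices. An element of infinite order has two fixed
points on the boundary of $G$, and everything commuting with it fixes both. So
the $g_v$ with $v$ in or adjacent to $\Lambda$ fix the same two points. The
pointwise stabiliser of these points has a homomorphism $\delta$ to $\Z$ with
finite kernel. Then $(\delta(g_v))_{v\in\Lambda}$ is a non-zero vector in the
kernel of the intersection matrix of $\Lambda$. This is impossible, since the
matrix is negative definite.
\qed

\end{document}
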